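\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsfonts,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem*{lem}{Lemma}
\newtheorem*{prop}{Proposition}
\newtheorem*{thm}{Theorem}
\newtheorem*{cor}{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eu}{\mathbf{eu}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\z}{\mathbf{z}}
\DeclareMathOperator{\edo}{End}
\DeclareMathOperator{\spc}{Spec}
\DeclareMathOperator{\homo}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\sig}{sig}

\title{Fibres of the Calogero--Moser map for rational Cherednik algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Gordon found the Poincar\'e polynomial of the zero fibre of the
Calogero--Moser map at a smooth point. We give a two variable formula
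which holds at every point of every fibre, for all complex reflection
groups and all parameters. For finite Coxeter groups and real
parameters we prove that Gordon's product of fake degrees persists at
all smooth points over the real locus, and that every point over this
locus is real. This extends the reality and transversality theorems of
Mukhin, Tarasov and Varchenko from symmetric groups to all finite
Coxeter groups. We also refine Gordon's multiplicity formula to a
signed count of real points given by character values.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{}
Let $W$ be a complex reflection group acting on $\h$, and let $H_c$ be
its rational Cherednik algebra at $t=0$, \cite{EG}. The spectrum of the
centre $Z_c$ of $H_c$ is a generalised Calogero--Moser space. It comes
with a finite morphism
$$\Upsilon:\spc(Z_c)\longrightarrow \h^*/W\times\h/W .$$
For a closed point $M$ of $\spc(Z_c)$, let $\OO_M$ be the local ring at
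$M$ of the scheme theoretic fibre through $M$. Gordon attached a point
$\Theta(S)\in\Upsilon^{-1}(0)$ to each simple $W$--module $S$. He proved
that if $M=\Theta(S)$ is smooth in $\spc(Z_c)$, then the Poincar\'e
polynomial of $\OO_M$ is a product of two fake degrees,
\cite[Theorem 5.6]{Go}. For a Coxeter group it is $f_S(t)f_S(t^{-1})$,
and in all cases $\dim\OO_M=\dim(S)^2$.

This theorem has two hypotheses: $M$ is smooth, and $M$ lies over the
origin. We give a formula which needs neither, and then study when it
is still a product.

\subsection{}\label{res1}
Let $M$ lie over the image of $(a,b)\in\h^*\times\h$, and let $W_a$ and
$W_b$ be the stabilisers of $a$ and $b$. The ring $\OO_M$ is no longer
graded. It does have a canonical double filtration by ideals, and hence
a Poincar\'e polynomial $p_M(q,t)$. Over the origin $p_M(t,t^{-1})$ is
the polynomial studied by Gordon. For a simple $H_c$--module $L$, let
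$L_a$ be the largest quotient on which $\C[\h^*]$ acts through $a$, and
$L^b$ the largest subspace on which $\C[\h]$ acts through $b$. The
following hold for all $W$, $c$, $a$ and $b$.
\begin{itemize}
\item The centre $Z_c$ is the equivariant centraliser of one explicit
$|W|\times|W|$ matrix of polynomials on $\h^*\times\h$. Evaluating at
$(a,b)$ splits $\C W$ into generalised eigenspaces $G_M$, which are
$W_a\times W_b$--modules.
\item At every point $M$, smooth or singular,
$$p_M(q,t)=\sum_{S,T}(G_M:S\otimes T^*)\,f_{S^*}(q)f_{T^*}(t),$$
where $S$ and $T$ run over the simple modules of $W_a$ and $W_b$.
\item If $M$ is smooth, with simple module $L$, then
$p_M(q,t)\geq f_{(L_a)^*}(q)f_{(L^b)^*}(t)$ coefficient by coefficient.
Equality holds exactly when $M$ annihilates $G_M$.
\end{itemize}

\subsection{}\label{res2}
The last inequality can be strict, even for the group of order two. Our
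main result is that this never happens in the real case. Let $W$ be a
finite Coxeter group and let $c$ be real.
\begin{itemize}
\item If $a$ and $b$ are real, every point $M$ of the fibre is real and
annihilates $G_M$. Thus $p_M$ can be read off from $H_c/MH_c$, whether
or not $M$ is smooth.
\item At every smooth point of such a fibre
$$p_M(q,t)=f_{L_a}(q)f_{L^b}(t),\qquad \dim\OO_M=\dim(L_a)\dim(L^b).$$
\item If $\spc(Z_c)$ is smooth then $L_a$ and $L^b$ are simple, and each
pair $(S,T)$ occurs at exactly
$\dim\homo_W(\Ind_{W_a}^WS,\Ind_{W_b}^WT)$ points of such a fibre.
\item Let $u,v\in W$ satisfy $u^2=v^2=1$, and let $(a,b)$ be close to the
origin with $\bar a=ua$ and $\bar b=vb$. The real points of the fibre
near a given $M\in\Upsilon^{-1}(0)$ have signed count
$\sum_{\Theta(S)=M}\chi_S(u)\chi_S(v)$. The case $u=v=1$ gives back
Gordon's multiplicity.
\end{itemize}

\subsection{}
We compare this with earlier work. Bonnaf\'e and Rouquier showed that
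$\dim\OO_M=\sum_{\Theta(S)=M}\dim(S)^2$ at every point of the zero fibre,
\cite{BR}. The graded form of this in \ref{zero} is a small step from
their work and Gordon's; our contribution concerns the other fibres.
They also described $\Upsilon$ by Gaudin operators on $\C W$ and made
systematic use of the Euler element. Gaudin operators have poles on the
reflecting hyperplanes. The matrices used here are polynomial, which is
what allows both $W_a$ and $W_b$ to be non--trivial. The rings attached
to smooth points of the zero fibre are studied further in \cite{Be2}
and \cite{Hi}.

For $W=\mathfrak{S}_n$ the fibres of $\Upsilon$ are governed by
intersections of Schubert cells, \cite{MTV3}, \cite{Be3}. In that case
the first three statements of \ref{res2} are forms of the reality and
transversality theorems of Mukhin, Tarasov and Varchenko, \cite{MTV1},
\cite{MTV2}. Gordon, Horozov and Yakimov proved the reality statement
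for $\mathfrak{S}_n$ using the Cherednik algebra, \cite{GHY}. The idea of
deducing reality and reducedness from the spectral theorem is due to
Mukhin, Tarasov and Varchenko. The idea of bounding the number of real
points by a signature is due to Mukhin and Tarasov, \cite{MT}; see also
\cite{LP}. Our argument is uniform in $W$, does not use the Bethe ansatz,
and allows $\spc(Z_c)$ to be singular, as it is for every $c$ in most
Coxeter types, \cite[Proposition 7.3]{Go}.

\subsection{}
Section 2 fixes notation, and Section 3 realises $Z_c$ by matrices. The
remaining statements of \ref{res1} are proved in Section 4, and those of
\ref{res2} in Section 5. Section 6 shows that the reality hypotheses are
needed, and records a sharper statement at singular points which we have
not been able to prove.

\section{Notation}
\subsection{}
Let $\mathcal{S}$ be the set of reflections in $W$ and let
$c:\mathcal{S}\to\C$ be constant on conjugacy classes. The algebra $H_c$
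is the quotient of $T(\h\oplus\h^*)\ast W$ by the relations
\begin{equation}\label{rel}
[x,x']=[y,y']=0,\qquad [y,x]=\sum_{s\in\mathcal{S}}c_s\,
\langle y,s(x)-x\rangle\, s
\end{equation}
for $x,x'\in\h$ and $y,y'\in\h^*$. The parameter used in \cite{Go} is
$(1-\det_{\h}s)c_s$. We grade $H_c$ by placing $\h$, $W$ and $\h^*$ in
degrees $1$, $0$ and $-1$. We write $\e$ for the trivial idempotent of
$\C W$, and put $A=\C[\h^*]^W\otimes\C[\h]^W$.

\subsection{}\label{facts}
We use the following results from \cite[Theorems 1.3, 1.6, 1.7, 3.1,
3.3 and Lemma 3.5]{EG} and \cite[Propositions 3.6 and 4.3]{Go}.
\begin{enumerate}
\item Multiplication $\C[\h^*]\otimes\C W\otimes\C[\h]\to H_c$ is
bijective.
\item $Z_c$ is an integrally closed domain which contains $A$ and is
finite over it. The inclusion defines $\Upsilon$.
\item The map $z\mapsto z\e$ is an isomorphism $Z_c\to\e H_c\e$.
\item If $M$ is a smooth point then $H_c/MH_c=\edo_{\C}(L)$ for a simple
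module $L$, and $L\cong\C W$ as a $W$--module.
\item For a simple $W$--module $S$, let
$\Delta(S)=H_c\otimes_{\C[\h]\ast W}S$, with $\h^*$ acting on $S$ by zero.
It has a unique simple graded quotient $L(S)$. The $L(S)$ are pairwise
non--isomorphic, and they are all the simple modules lying over the
origin. The point $\Theta(S)$ is the annihilator of $L(S)$ in $Z_c$.
\end{enumerate}

\subsection{}
For $a\in\h^*$ and $b\in\h$, let $\n_a\subset\C[\h^*]$ and
$\n_b\subset\C[\h]$ be the corresponding maximal ideals. We write
$\Upsilon^{-1}(a,b)$ for the set of closed points over $(Wa,Wb)$. For an
$H_c$--module $L$ put
$$L_a=L/\n_aL,\qquad L^b=\{l\in L:\n_b\,l=0\}.$$
These are modules for $W_a$ and $W_b$ respectively.

By Steinberg's theorem $W_a$ and $W_b$ are generated by reflections,
\cite{St}. If $E$ is a finite dimensional module for a reflection
subgroup $W'$, its \textit{fake degree} is
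$$f_E(t)=\sum_i\dim\homo_{W'}\bigl(E,\C[\h^*]^{co W'}_i\bigr)t^i,$$
where $\C[\h^*]^{co W'}$ is the coinvariant algebra of $W'$. This algebra
affords the regular representation, so $f_E(1)=\dim E$.

\section{The centre as an algebra of matrices}
\subsection{}\label{defG}
For $(a,b)\in\h^*\times\h$ set
$$G(a,b)=\frac{H_c}{\n_aH_c+H_c\n_b}.$$
By \ref{facts}(1) the elements of $W$ form a basis of this space, and we
use them to identify it with $\C W$. Multiplication by the centre gives
a representation
$$\rho_{a,b}:Z_c\longrightarrow\edo_{\C}(\C W).$$
Expanding $zw$ by \ref{facts}(1) shows that the entries of
$\rho_{a,b}(z)$ are polynomials in $(a,b)$. An element of $A$ acts by its
value at $(a,b)$.

For $g,g'\in W$ let $J_{g,g'}$ be the operator $w\mapsto gwg'^{-1}$ on
$\C W$. The map $h\mapsto ghg'^{-1}$ on $H_c$ is $Z_c$--linear and carries
$\n_aH_c+H_c\n_b$ to $\n_{ga}H_c+H_c\n_{g'b}$. Therefore
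\begin{equation}\label{equiv}
\rho_{ga,g'b}(z)=J_{g,g'}\,\rho_{a,b}(z)\,J_{g,g'}^{-1}.
\end{equation}
In particular $W_a\times W_b$ acts on $G(a,b)$ and commutes with $Z_c$.
So the decomposition into generalised eigenspaces
$$G(a,b)=\bigoplus_{M\in\Upsilon^{-1}(a,b)}G_M$$
is one of $W_a\times W_b$--modules.

\subsection{}\label{euler}
Let $\{x_i\}$ and $\{y_i\}$ be dual bases of $\h$ and $\h^*$, and put
$\z=\sum_sc_ss$. From (\ref{rel}) we get
$$\Bigl[\sum_ix_iy_i,x\Bigr]=\sum_sc_s(s(x)-x)s=[\z,x],\qquad
\Bigl[\sum_ix_iy_i,y\Bigr]=\sum_sc_s\,s\cdot(y-s^{-1}(y))=[\z,y].$$
Hence the Euler element $\eu=\sum_ix_iy_i-\z$, which commutes with $W$,
is central. Write $E(a,b)=\rho_{a,b}(\eu)$. Since
$x_iy_iw=x_i\cdot w\cdot w^{-1}(y_i)$, we have
\begin{equation}\label{matrix}
E(a,b):\ w\longmapsto\langle a,wb\rangle\,w-\sum_{s\in\mathcal{S}}c_s\,sw .
\end{equation}

Choose $(a,b)$ so that the numbers $\langle a,wb\rangle$ are distinct. As
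$\lambda\to\infty$, the matrix $\lambda^{-1}E(\lambda a,b)$ tends to the
diagonal matrix with these entries. It follows that $E(a,b)$ has $|W|$
distinct eigenvalues on a dense Zariski open subset of $\h^*\times\h$.

\subsection{}\label{central}
The matrix (\ref{matrix}) determines the centre, and with it the spaces
$G_M$.
\begin{prop}
The map $\rho$ is an isomorphism from $Z_c$ onto the algebra of
polynomial maps $\h^*\times\h\to\edo_{\C}(\C W)$ which commute with $E$
and are equivariant in the sense of $(\ref{equiv})$.
\end{prop}
\begin{proof}
If $\rho(z)=0$ then $z\in\n_aH_c+H_c\n_b$ for all $(a,b)$, and so $z=0$ by
\ref{facts}(1).

Let $F$ be an equivariant polynomial map commuting with $E$. Over the
function field of $\h^*\times\h$ the matrix $E$ has distinct eigenvalues.
So $F=\sum_{k<|W|}\phi_kE^k$ for unique rational functions $\phi_k$. By
uniqueness the $\phi_k$ are $W\times W$--invariant, and so lie in the
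fraction field of $A$. Thus $F$ corresponds to the element
$z=\sum\phi_k\eu^k$ of the fraction field of $Z_c$. The characteristic
polynomial of $F$ has coefficients in $A$, so $z$ is integral over $A$.
By \ref{facts}(2), $z\in Z_c$.
\end{proof}

\subsection{}\label{symm}
\begin{lem}
Suppose that $c_s=c_{s^{-1}}$ for all $s\in\mathcal{S}$. Then, for all
$z\in Z_c$ and all $(a,b)$, the matrix of $\rho_{a,b}(z)$ in the basis $W$
is symmetric.
\end{lem}
\begin{proof}
The hypothesis says that (\ref{matrix}) is symmetric. Wherever $E(a,b)$
has distinct eigenvalues, $\rho_{a,b}(z)$ is a polynomial in $E(a,b)$ and
so is symmetric too. These points are dense by \ref{euler}, and the
entries of $\rho_{a,b}(z)$ are polynomial in $(a,b)$.
\end{proof}

\section{On the fibres of $\Upsilon$}
\subsection{}\label{filt}
Fix $(a,b)$, and let $\mathfrak{m}\subset A$ be the maximal ideal of its
image. Let $R$ and $R'$ be the quotients of $\C[\h^*]$ and $\C[\h]$ by the
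ideals generated by the $W$--invariants vanishing at $a$ and at $b$. Let
$\mathfrak{r}$ and $\mathfrak{r}'$ be their radicals. Since $A$ is
central, \ref{facts}(1) gives
$$\overline{H}=H_c/\mathfrak{m}H_c=R\otimes\C W\otimes R'.$$
The subspaces
$$\overline{H}^{i,j}=\mathfrak{r}^i\,\overline{H}\,\mathfrak{r}'^j
=\mathfrak{r}^i\otimes\C W\otimes\mathfrak{r}'^j$$
are stable under $Z_c$, and under left and right multiplication by $W$.

By \ref{facts}(3) we have
$\e\overline{H}\e\cong Z_c/\mathfrak{m}Z_c=\bigoplus_M\OO_M$, where $M$ runs
over $\Upsilon^{-1}(a,b)$. Let $\OO_M^{i,j}$ be the component of the ideal
$\e\overline{H}^{i,j}\e$ in $\OO_M$, and define
$$\gr^{i,j}\OO_M=\frac{\OO_M^{i,j}}{\OO_M^{i+1,j}+\OO_M^{i,j+1}},\qquad
p_M(q,t)=\sum_{i,j}\dim(\gr^{i,j}\OO_M)\,q^it^j .$$
Define $\gr^{i,j}\overline{H}$ in the same way. The subspaces
$\overline{H}^{i,j}+\overline{H}^{i+1,0}$, in lexicographic order, form a
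chain with successive quotients $\gr^{i,j}\overline{H}$. Multiplying by
$\e$ on both sides and localising at $M$ are exact operations. Hence
$\gr^{i,j}\OO_M$ is the localisation at $M$ of
$\e(\gr^{i,j}\overline{H})\e$, and $p_M(1,1)=\dim\OO_M$.

\subsection{}\label{general}
\begin{thm}
Let $W$ and $c$ be arbitrary and let $M\in\Upsilon^{-1}(a,b)$. There are
isomorphisms of $Z_c$--modules
\begin{equation}\label{layers}
\gr^{i,j}\OO_M\cong\Bigl(\C[\h^*]^{co W_a}_i\otimes G_M\otimes
\C[\h]^{co W_b}_j\Bigr)^{W_a\times W_b},
\end{equation}
with $Z_c$ acting on the middle factor. Consequently
$$p_M(q,t)=\sum_{S,T}(G_M:S\otimes T^*)\,f_{S^*}(q)f_{T^*}(t),$$
where $S$ and $T$ run over the simple modules of $W_a$ and $W_b$. In
particular $\dim\OO_M=\dim G_M$.
\end{thm}
\begin{proof}
The algebra $R$ is a product of local algebras, one for each point of the
orbit $Wa$. The map $\h^*/W_a\to\h^*/W$ is \'etale at the image of $a$, and
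translation by $a$ commutes with $W_a$. So the factor of $R$ at $a$ is
$W_a$--equivariantly isomorphic to $\C[\h^*]^{co W_a}$. Thus
$\mathfrak{r}^i/\mathfrak{r}^{i+1}$ is a direct sum indexed by $Wa$. Its
summand at $a$ is annihilated by $\n_a$ and is isomorphic to
$\C[\h^*]^{co W_a}_i$. The same applies to $R'$.

Multiplication gives an isomorphism
$$(\mathfrak{r}^i/\mathfrak{r}^{i+1})\otimes_R\overline{H}\otimes_{R'}
(\mathfrak{r}'^j/\mathfrak{r}'^{j+1})\longrightarrow\gr^{i,j}\overline{H}.$$
It is equivariant for $W\times W$. It is also linear for the action of
$Z_c$ on the middle factor, because $Z_c$ is central. The left hand side
is a direct sum indexed by $Wa\times Wb$, and $W\times W$ permutes the
summands transitively. The summand at $(a,b)$ is
$$\C[\h^*]^{co W_a}_i\otimes G(a,b)\otimes\C[\h]^{co W_b}_j .$$
Now $\e(\gr^{i,j}\overline{H})\e$ is the space of $W\times W$--invariants.
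By Frobenius reciprocity it is isomorphic to the space of
$W_a\times W_b$--invariants in this summand. Localising at $M$ gives
(\ref{layers}).

The space $(\C[\h^*]^{co W_a}\otimes S)^{W_a}$ has Poincar\'e polynomial
$f_{S^*}(q)$. As $\C[\h]^{co W_b}_j$ is dual to $\C[\h^*]^{co W_b}_j$, the
space $(T^*\otimes\C[\h]^{co W_b})^{W_b}$ has Poincar\'e polynomial
$f_{T^*}(t)$. This proves the formula, and setting $q=t=1$ gives the
dimension.
\end{proof}

\subsection{}\label{simples}
We next compare $G_M$ with the simple modules at $M$.
\begin{prop}
Let $M\in\Upsilon^{-1}(a,b)$, and let $L$ run over the simple
$H_c$--modules annihilated by $M$. There is a surjection of
$W_a\times W_b$--modules
\begin{equation}\label{surj}
G_M\longrightarrow\bigoplus_LL_a\otimes(L^b)^* .
\end{equation}
Hence, coefficient by coefficient,
\begin{equation}\label{ineq}
p_M(q,t)\geq\sum_Lf_{(L_a)^*}(q)\,f_{(L^b)^*}(t).
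\end{equation}
If $M$ is smooth, equality holds if and only if $MG_M=0$.
\end{prop}
\begin{proof}
By the density theorem $H_c/MH_c$ maps onto $\bigoplus_L\edo_{\C}(L)$. The
subspace $\n_a\edo_{\C}(L)$ consists of the maps with image in $\n_aL$.
The subspace $\edo_{\C}(L)\n_b$ consists of the maps vanishing on $L^b$.
The quotient of $\edo_{\C}(L)$ by their sum is therefore
$\homo_{\C}(L^b,L_a)$. We obtain a surjection
$$G_M/MG_M=\frac{H_c}{MH_c+\n_aH_c+H_c\n_b}\longrightarrow
\bigoplus_LL_a\otimes(L^b)^*,$$
and (\ref{ineq}) follows from Theorem \ref{general}. If $M$ is smooth this
surjection is bijective by \ref{facts}(4). In that case (\ref{surj}) is
bijective exactly when $MG_M=0$.
\end{proof}

\subsection{}\label{zero}
Take $a=b=0$. Then $L(S)/\n_0L(S)=S$, and $S\subseteq L(S)$ is annihilated
by $\h^*$. Since $\sum_S\dim(S)^2=|W|=\dim G(0,0)$, the surjections
(\ref{surj}) force
\begin{equation}\label{atzero}
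G_M\cong\bigoplus_{\Theta(S)=M}S\otimes S^*,\qquad
p_M(q,t)=\sum_{\Theta(S)=M}f_{S^*}(q)f_{S^*}(t).
\end{equation}
Here $\gr^{i,j}\overline{H}$ lies in degree $i-j$. So $p_M(t,t^{-1})$ is the
Poincar\'e polynomial of the graded algebra $\OO_M$, which is the
quantity computed in \cite[Theorem 5.6]{Go} when $M$ is smooth. The
first factor is written there as a shift of $f_S$. For Coxeter groups,
where $S\cong S^*$, the two expressions are identical.

\subsection{}\label{irr}
When the whole of $\spc(Z_c)$ is smooth, every point has a label
generalising $\Theta^{-1}$. The argument is close to those of
\cite{Be2}.
\begin{lem}
Suppose that $\spc(Z_c)$ is smooth, and let $L$ be a simple
$H_c$--module lying over $(a,b)$. Then $L_a$ is a simple $W_a$--module and
$L^b$ is a simple $W_b$--module.
\end{lem}
\begin{proof}
Let $H'$ be the Cherednik algebra of $W_b$ acting on $\h$, with the
restriction of $c$ as parameter. We use the following consequence of
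\cite[Theorem 3.2]{BE}; see \cite{Be1} for the case $t=0$. Taking the
generalised $b$--eigenspace of $\C[\h]$ is an equivalence from the finite
dimensional $H_c$--modules supported on $Wb$ to the finite dimensional
$H'$--modules on which $\h^*$ is nilpotent. The action of $W_b$ is
unchanged, and $y\in\h^*\subset H'$ acts as $y-\langle y,b\rangle$.

Let $L'$ correspond to $L$, so that $L^b$ is the non--zero subspace of
$L'$ annihilated by $\h^*$. We have $L\cong\Ind_{W_b}^WL'$ as a
$W$--module, so $\dim(L')^{W_b}=1$ by \ref{facts}(4). For the same reason
each of the $H'$--modules $L(T)$, for $T$ a simple $W_b$--module, has a
non--zero invariant vector. By \ref{facts}(3) for $H'$, a simple module
with such a vector is determined by its central character. Central
elements of non--zero degree annihilate $L(T)$. So the $L(T)$ are
distinguished by the central elements of degree zero.

A central element of degree zero acts on $\Delta(T)$ by the same scalar
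as on $L(T)$, since both are generated by $T$. If $T$ occurs in $L^b$ then
$L'$ is a quotient of $\Delta(T)$. Hence only one $T$ occurs.

Lift an invariant vector of $L(T)$ to a homogeneous invariant vector of
$\Delta(T)$. This lift generates $\Delta(T)$, because $L(T)$ is the only
simple graded quotient. So
$\homo_{W_b}(T,L^b)=\homo_{H'}(\Delta(T),L')$ embeds in $(L')^{W_b}$, and $T$
occurs once.

Finally, $(L_a)^*$ is the $a$--eigenspace of the right module $L^*$. The
opposite algebra of $H_c$ is a rational Cherednik algebra for $W$ acting
on $\h^*$, and has the same centre. So the same argument applies to
$L_a$.
\end{proof}

\subsection{}\label{smoothcor}
If $\spc(Z_c)$ is smooth, we say that $M\in\Upsilon^{-1}(a,b)$ has
\textit{type} $(S,T)$ when its simple module satisfies $L_a\cong S$ and
$L^b\cong T$.
\begin{cor}
Suppose that $\spc(Z_c)$ is smooth. If $M$ has type $(S,T)$ then
$$p_M(q,t)=\mu_M\,f_{S^*}(q)f_{T^*}(t)$$
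for a positive integer $\mu_M$, which equals $1$ exactly when $MG_M=0$.
The sum of the $\mu_M$ over the points of type $(S,T)$ in
$\Upsilon^{-1}(a,b)$ is $\dim\homo_W(\Ind_{W_a}^WS,\Ind_{W_b}^WT)$.
\end{cor}
\begin{proof}
We saw in \ref{simples} that $G_M/MG_M\cong S\otimes T^*$. Each
$M^kG_M/M^{k+1}G_M$ is a quotient of a sum of copies of this module, so
$G_M\cong(S\otimes T^*)^{\oplus\mu_M}$ for some $\mu_M\geq1$. The first
claim now follows from Theorem \ref{general}. The sum of the $\mu_M$ is
the multiplicity of $S\otimes T^*$ in $\C W=\bigoplus_UU\otimes U^*$, where
$U$ runs over the simple $W$--modules. This multiplicity is
$\sum_U(U:S)(U:T)$, and Frobenius reciprocity finishes the proof.
\end{proof}

\section{The Coxeter group case}
\subsection{}
In this section $W$ is a finite Coxeter group, $\h=\h_{\R}\otimes\C$, and
$c$ takes real values. All modules for $W_a$ and $W_b$ are then
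self--dual. The relations (\ref{rel}) define a real form of $H_c$, whose
centre $Z_{\R}$ satisfies $Z_c=Z_{\R}\otimes\C$. This gives a complex
conjugation $M\mapsto\overline{M}$ on $\spc(Z_c)$. We call $M$
\textit{real} if $M=\overline{M}$, that is, if every $z\in Z_{\R}$ has a real
value $z(M)$. For $z\in Z_{\R}$ the entries of $\rho_{a,b}(z)$ are
polynomials with real coefficients, so
\begin{equation}\label{conj}
\overline{\rho_{a,b}(z)}=\rho_{\bar a,\bar b}(z).
\end{equation}

\subsection{}\label{main}
\begin{thm}
Let $a\in\h_{\R}^*$ and $b\in\h_{\R}$, and let $M\in\Upsilon^{-1}(a,b)$.
\begin{enumerate}
\item The point $M$ is real.
\item The ideal $M$ annihilates $G_M$ and each $\gr^{i,j}\OO_M$. Thus
Theorem \ref{general} computes $p_M$ from
$$G_M=\frac{H_c}{MH_c+\n_aH_c+H_c\n_b}.$$
\item If $M$ is smooth, with simple module $L$, then
$$p_M(q,t)=f_{L_a}(q)f_{L^b}(t),\qquad\dim\OO_M=\dim(L_a)\dim(L^b).$$
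\item If $W_a$ and $W_b$ are trivial, the fibre consists of $|W|$ reduced
real points.
\end{enumerate}
\end{thm}
\begin{proof}
Reflections in $W$ are involutions, so Lemma \ref{symm} applies. Together
with (\ref{conj}) it shows that $\rho_{a,b}(Z_{\R})$ is a commuting family
of real symmetric matrices. Such a family is simultaneously
diagonalisable with real eigenvalues. Hence $G_M$ is an eigenspace, that
is, $MG_M=0$. By Theorem \ref{general} we have $\dim G_M=\dim\OO_M>0$. So
for $z\in Z_{\R}$ the number $z(M)$ is an eigenvalue of $\rho_{a,b}(z)$, and
is real. This proves (1), and (2) follows from (\ref{layers}).

Part (3) is now the case of equality in Proposition \ref{simples}. In (4)
we have $\OO_M=\gr^{0,0}\OO_M$. This is annihilated by $M$, so $\OO_M=\C$.
There are then $\dim G(a,b)=|W|$ points.
\end{proof}

\subsection{}\label{count}
Combining Theorem \ref{main} with Corollary \ref{smoothcor}, we can list
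all the Poincar\'e polynomials over the real locus when $\spc(Z_c)$ is
smooth. This applies in type $A$ for $c\neq0$ and in type $B$ for generic
real $c$, \cite[Corollary 1.14]{EG}. At $a=b=0$ it is Gordon's
\cite[Corollary 5.8]{Go}.
\begin{cor}
Suppose that $\spc(Z_c)$ is smooth and that $a$ and $b$ are real. For all
simple modules $S$ of $W_a$ and $T$ of $W_b$, the fibre
$\Upsilon^{-1}(a,b)$ has exactly
$$\dim\homo_W(\Ind_{W_a}^WS,\Ind_{W_b}^WT)$$
points of type $(S,T)$. Each has Poincar\'e polynomial $f_S(q)f_T(t)$ and
multiplicity $\dim(S)\dim(T)$.
\end{cor}

\subsection{}
The real case also controls the general point of each complex stratum.
\begin{cor}
Let $X\subseteq\h^*$ and $Y\subseteq\h$ be intersections of reflecting
hyperplanes. Parts $(2)$ and $(3)$ of Theorem \ref{main} hold for all
$(a,b)$ in a dense Zariski open subset of $X\times Y$.
\end{cor}
\begin{proof}
Choose finitely many generators of $Z_c$. The set of $(a,b)\in X\times Y$
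at which they all act diagonalisably is constructible. It contains the
real points, which are Zariski dense, so it contains a dense open set.
The proofs of (2) and (3) used only diagonalisability.
\end{proof}
Rescaling $\h^*$ identifies $H_c$ with $H_{\lambda c}$ for
$\lambda\in\C^*$. So if $W$ has one class of reflections, this corollary
holds for every complex parameter.

\subsection{}\label{forms}
The quotient $\h^*/W\times\h/W$ has real points which do not come from
real pairs $(a,b)$. Let $u,v\in W$ satisfy $u^2=v^2=1$, and suppose that
\begin{equation}\label{twist}
\bar a=ua,\qquad\bar b=vb.
\end{equation}
Every real point of the quotient with trivial stabilisers arises in this
way. Let $(-,-)$ be the Hermitian form on $\C W$ for which $W$ is
orthonormal. The operator $J=J_{u,v}$ is a self--adjoint involution, so
$$(g,g')_J=(Jg,g')$$
is a non--degenerate Hermitian form. For $z\in Z_{\R}$, Lemma \ref{symm},
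(\ref{conj}) and (\ref{equiv}) show that the conjugate transpose of
$\rho_{a,b}(z)$ is
$$\rho_{ua,vb}(z)=J\rho_{a,b}(z)J.$$
So $\rho_{a,b}(z)$ is self--adjoint for $(-,-)_J$. It follows that $G_N$ and
$G_{N'}$ are orthogonal for this form unless $N'=\overline{N}$.

If $N\in\Upsilon^{-1}(a,b)$ is real, the form is therefore non--degenerate
on $G_N$. Let $\sig(N)$ be its signature there, the number of positive
squares minus the number of negative ones. By Theorem \ref{general} we
have $|\sig(N)|\leq\dim\OO_N$, and $\sig(N)=\pm1$ at a reduced point.

\subsection{}
The points of $\Upsilon^{-1}(0)$ are real. Choose $z\in Z_{\R}$ taking
distinct values at them, and pairwise disjoint open discs $D_M\subset\C$
centred at these values. For $(a,b)$ sufficiently close to the origin
the eigenvalues of $\rho_{a,b}(z)$ lie in these discs. We then say that
$N\in\Upsilon^{-1}(a,b)$ is \textit{near} $M$ if $z(N)\in D_M$. Since
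$\Upsilon$ is finite, these are the points which tend to $M$ as $(a,b)$
tends to the origin. Write $\chi_S$ for the character of $S$.
\begin{thm}
Let $M\in\Upsilon^{-1}(0)$, smooth or not. If $(a,b)$ satisfies
$(\ref{twist})$ and is sufficiently close to the origin, then
$$\sum_N\sig(N)=\sum_{\Theta(S)=M}\chi_S(u)\chi_S(v),$$
where $N$ runs over the real points of $\Upsilon^{-1}(a,b)$ near $M$. In
particular, the number of these points, counted with multiplicity, is at
least the absolute value of the right hand side.
\end{thm}
\begin{proof}
Let $V(a,b)$ be the sum of the $G_N$ over all points $N$ near $M$. This is
the spectral subspace of $\rho_{a,b}(z)$ for the disc $D_M$, so it varies
continuously with $(a,b)$.

By (\ref{atzero}), $V(0,0)$ is the two--sided ideal
$\bigoplus_{\Theta(S)=M}S\otimes S^*$ of $\C W$. It is stable under $J$. So
$(-,-)_J$ is non--degenerate on it, and its signature there is the trace
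of $J$, namely $\sum_{\Theta(S)=M}\chi_S(u)\chi_S(v)$. By continuity the
form is non--degenerate on $V(a,b)$, with the same signature, for all
small $(a,b)$.

Now assume (\ref{twist}). The set of points near $M$ is stable under
conjugation. By \ref{forms}, $V(a,b)$ is the orthogonal sum of the $G_N$
with $N$ real and the $G_N\oplus G_{\overline{N}}$ with
$N\neq\overline{N}$. A summand of the second kind is non--degenerate and
is the sum of two isotropic subspaces, so it has signature zero.
\end{proof}
For $u=v=1$ every point is real and $\sig(N)=\dim\OO_N$, so the theorem
reduces to $\dim\OO_M=\sum_{\Theta(S)=M}\dim(S)^2$.

\section{Remarks}
\subsection{}
The hypotheses of Section 5 cannot simply be dropped. Let $W$ be cyclic
of order $\ell$, acting on $\C$. In the basis of primitive idempotents of
$\C W$ the element $\z$ is diagonal, with entries $k_1,\ldots,k_\ell$
subject only to $\sum k_j=0$. The first term of (\ref{matrix}) becomes
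$ab$ times a cyclic permutation matrix. So $E(a,b)$ has characteristic
polynomial
$$\prod_{j=1}^{\ell}(X+k_j)-(ab)^{\ell}.$$
If $ab\neq0$ then $E(a,b)$ has a cyclic vector, and a repeated root gives
a non--trivial Jordan block. By Theorem \ref{general} the fibre is then
non--reduced, although $W_a$ and $W_b$ are trivial.

For $\ell=2$ this happens when $(ab)^2+c^2=0$ and $c\neq0$. So Theorem
\ref{main} fails if any one of $a$, $b$ and $c$ is allowed to be
non--real. For $\ell\geq3$ and distinct real $k_j$, the polynomial
$\prod(X+k_j)$ has a positive local maximum. So for these groups it
happens even with $a$, $b$ and all the $k_j$ real.

\subsection{}
At a singular point over the real locus, Theorem \ref{main} expresses
$p_M$ through $H_c/MH_c$. One would like to replace this algebra by its
semisimple quotient.

\smallskip\textbf{Problem:} For $W$ a finite Coxeter group and $a$, $b$,
$c$ real, is (\ref{ineq}) an equality at every singular point?
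\smallskip

\noindent Equivalently, is $\C W\cong\bigoplus_LL_a\otimes L^b$, with $L$
running over all simple modules lying over $(a,b)$? This holds at the
origin by \ref{zero}, and for every fibre made up of smooth points by
Theorem \ref{main}. We have not proved it in general. What remains is to
show that the radical of $H_c/MH_c$ has zero image in $G_M$.

\end{document}
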